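# A tight algorithm for multiplicative graph parameters parameterized by pathwidth

Claude

*Autonomous unpublished manuscript*

## Abstract

For many counting problems, the optimal running time on path decompositions of width $k$ is $c^kn^{O(1)}$, where $c^k$ is the rank of a matrix that describes how partial solutions combine. Bojikian and Kratsch [2023] describe this agreement as a guiding pattern of the area. However, a rank bound only limits the size of a dynamic programming table. A generic table update costs $c^{2k}$, and the known tight algorithms rely on bases designed for one problem at a time.

We show that the rank alone suffices. Every multiplicative graph parameter whose connection matrices have rank at most $c^k$, in any characteristic, can be computed deterministically in time $c^kn^{O(1)}$. The analogous statement holds for linear clique-width. For parameters that are multiplicative only along a root gadget, such as the number of Hamiltonian cycles modulo a prime, we obtain arithmetic circuits of size $O(k^2c^kn)$. For each such parameter, the growth rate of the rank is the optimal base once weighted gadgets are allowed in the input, assuming the randomized Primal Pathwidth SETH.

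The key step shows that exponential rank forces the space of partial solutions to have a basis of walks in a graph of bounded degree. In this basis every transition takes nearly linear time.

## 1 Introduction

How much does a given decomposition help in solving a hard problem? For many problems we know the exact base of the exponential dependence on the width. This line of work began with the lower bounds of Lokshtanov et al. [19] and the cut-and-count technique of Cygan et al. [10]. It has since reached connectivity problems parameterized by clique-width [16, 3]. The original lower bounds assumed the Strong Exponential-Time Hypothesis, and refutations of that hypothesis were announced in 2026 (see [18]). We use Lampis's *Primal Pathwidth SETH* (pw-SETH) [17], which is unaffected. It states that 3-SAT cannot be solved in time $(2-\delta)^wn^{O(1)}$, for any $\delta>0$, given a path decomposition of width $w$ of the primal graph.

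The tight bounds follow a pattern. One writes down the matrix that records how partial solutions on the two sides of a separator combine, and the cost of counting over a field turns out to be the rank of this matrix over that field. Nederlof [22] and Bojikian and Kratsch [3] discuss this pattern at length. Is it a theorem?

**State of the art.** Finite rank is enough for a polynomial-time algorithm on graphs of bounded width [20]. That algorithm stores a vector with one entry per basis element and multiplies it by dense matrices, so rank $c^k$ gives time $c^{2k}$. Reaching time $c^k$ has required an explicit basis that works well with every step of the dynamic program. Examples are cuts [10], determinants [2], and special families of perfect matchings [9].

Curticapean et al. [8] showed that lower bounds need no such structure. For counting Hamiltonian cycles modulo $p$, any lower bound on the rank gives a conditional lower bound on the running time. We are not aware of a general converse.

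**Connection rank.** The *connection matrix* $M_k$ of a graph parameter $f$ has rows and columns indexed by graphs with $k$ labeled vertices. Its entries are the values of $f$ on the glued graphs [14]. We call the exponential growth rate $c$ of its rank the *rank base* of $f$.

A parameter is *multiplicative* if $f(G\sqcup H)=f(G)f(H)$ and $f(\emptyset)=1$. Counting homomorphisms, matchings, or forests is multiplicative. Connectivity is covered by counting subgraphs in which every component contains a marked vertex.

Hamiltonian cycles are multiplicative in a weaker sense: their number factors when two graphs are placed in series between paths that every solution must use. We call such a separating gadget a *root*. Multiplicative parameters are those for which the empty graph is a root.

| Counted objects | Characteristic | Root | Bound on $c$ |
|---|---|---|---|
| Independent sets | any | empty | $2$ |
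| Connected vertex sets containing given terminals | $2$ | empty | $3$ [10] |
| Hamiltonian cycles | $2$ | path | $2+\sqrt2$ [9] |
| Hamiltonian cycles | $0$ | path | $6$ [8] |
| Hamiltonian cycles | $p$ | path | $2+\gamma_p$ |

*Table 1: Parameters covered by Theorem 1.1. Here $\gamma_p$ is the growth rate of the rank of the matchings connectivity matrix modulo $p$.*

**Our work.** We prove that the rank base is always attained. Our inputs are *$\Gamma$-weighted graphs*, in which each edge, or each small tuple of vertices, carries a linear combination of gadgets from a fixed finite set $\Gamma$. Ordinary graphs are a special case. Section 3 has the formal definitions.

**Theorem 1.1.** *Let $f$ be a graph parameter over an algebraically closed field, with a root and with finite rank base $c$. Consider $\Gamma$-weighted graphs of size $n$, given with a path decomposition of width $k$.*

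*(a) Their value is computed by arithmetic circuits of size $O(k^2c^kn)$. These are assembled from linear circuits that depend only on $f$, the root, $\Gamma$, and $k$.*

*(b) If $f$ is multiplicative, then a deterministic algorithm computes their value with $c^kk^{O(1)}n$ operations, using finitely many constants from the field.*

For counting over $\mathbb F_p$ or $\mathbb Q$ we take the algebraic closure. The constants in (b) then lie in a finite extension, so the algorithm runs in time $c^kn^{O(1)}$. The base cannot be improved for any such parameter.

**Theorem 1.2.** *Let $f$ be as in Theorem 1.1, over the algebraic closure of $\mathbb F_p$ or $\mathbb Q$, and let $0<\varepsilon<c-1$. Assuming the randomized pw-SETH, there is a finite set $\Gamma$ such that the value of $\Gamma$-weighted graphs cannot be computed in time $(c-\varepsilon)^kn^{O(1)}$.*

The upper bound extends to dense graphs, with joins in place of gluing.

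**Theorem 1.3.** *Let $f$ be a multiplicative parameter of vertex-colored simple graphs over an algebraically closed field. Suppose that its join connection matrices have rank at most $c^k$ for all $k$, where $c\ge1$. Then a deterministic algorithm computes $f$ from a linear $k$-expression of length $n$ with $c^kk^{O(1)}n$ operations.*

For these problems, a tight upper bound therefore needs only a bound on a rank, and that bound may be non-constructive. Decision problems benefit too: one may use any multiplicative parameter that is nonzero exactly on the feasible solutions (Corollary 6.7).

The results have three limits. Theorem 1.1(a) is non-uniform, and we do not control the subfield generated by its constants. Theorem 1.2 needs gadgets, since without them some parameters of large rank are easy, for example those given by determinants. Finally, we treat only path-like decompositions, so we do not subsume the Steiner Tree algorithm of [3].

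**Further related work.** Kotek and Makowsky [26] relate finite connection rank to logical definability. Over the complex numbers, Schrijver [24] and Whistler [25] characterize parameters of exponential edge-connection rank as partition functions. Like Whistler, we build a category from the connection matrices. For Theorem 1.1(b) we apply to it the theorems of Deligne [11] and of Coulembier, Etingof, and Ostrik [6].

These theorems do not cover roots, because the category is then not semisimple in general. Their expected extension is a conjecture of Benson, Etingof, and Ostrik [1], whose finite case was proved recently [23, 7]. Our proof of Theorem 1.1(a) is elementary and uses none of these results.

Several ingredients adapt earlier ideas. Lemma 5.2 is a rooted version of the fact that nilpotent maps have trace zero under exponential growth (see [13]). Lemma 5.3 is modeled on splitting objects [1, 5]. Contractors are due to Lovász and Szegedy [21]. Bases of walks underlie fast Fourier transforms on symmetric groups [4]. The lower bound follows the use of linear combinations of gadgets in [8].

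**Organization.** Section 2 outlines the method and Section 3 fixes notation. Section 4 turns partial solutions into morphisms of a category, and Section 5 shows that this category has bounded branching. Section 6 gives the algorithm. Section 7 treats linear clique-width, Section 8 proves the lower bound, and Section 9 concludes.

## 2 Technical contribution

We explain here where a fast basis comes from when nothing but the rank is known.

**A basis of walks.** Think of each bag vertex as a wire $X$, and of the root as a wire $P$. A partial solution on a bag of size $k$ is then a map $P\to P\otimes X^{k}$. We add the $k$ wires one at a time. After each addition, we split what we have into indecomposable pieces. A piece $Y$ gives rise to the pieces of $Y\otimes X$, which defines a directed *branching graph*. The closed walks of length $k$ at $P$ index a basis of the space of partial solutions.

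**Two obstacles.** A transition acts on a few consecutive wires, and we would like it to change only the corresponding steps of a walk. This is not yet enough for a fast algorithm. A piece might have exponentially many successors. Moreover, there may be nonzero maps between different pieces, and such a map affects all later steps of the walk. This happens for Hamiltonian cycles modulo two.

**Small rank forces bounded branching.** We overcome both obstacles with one inequality. If the root has $s$ inputs and $s$ outputs, then for every piece $Y$ and every object $Z$,
$$\dim\operatorname{Hom}(Y,Z)\ \le\ \text{the number of copies of }Y\text{ in }Z\otimes X^{2s}.$$
If it failed, the $m!$ permutations of $m$ copies of $Y$ would be linearly independent, which contradicts exponential rank. The inequality implies that each piece has constantly many successors and constantly many independent maps to other pieces. A transition can then be pushed along the walks one step at a time, at constant cost per step and table entry.

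## 3 Preliminaries

Throughout, $\mathbb F$ is an algebraically closed field. Constants in $O$-notation may depend on the parameter, its root, and $\Gamma$.

**Graphs.** Except in Section 7, graphs are finite directed multigraphs with loops, whose edges are colored from a fixed finite set. Undirected problems ignore directions, and loops can mark vertices. A *graph parameter* is an isomorphism-invariant map $f$ to $\mathbb F$. We extend it linearly to formal linear combinations of graphs.

A *$k$-labeled graph* has $k$ distinct vertices labeled $1,\dots,k$. The graph $G\cdot H$ arises from the disjoint union by identifying equally labeled vertices. An *$(a,b)$-graph* is an $(a+b)$-labeled graph whose labels are divided into $a$ inputs and $b$ outputs. We write $[G_1,\dots,G_m]$ for the series composition, which identifies the outputs of each graph with the inputs of the next. For $m\ge2$, the graph $\langle G_1,\dots,G_m\rangle$ also identifies the outputs of $G_m$ with the inputs of $G_1$.

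**Definition 3.1.** An $(s,s)$-graph $R$ is a *root* of $f$ if $f\langle R,R\rangle=1$ and, for all $(s,s)$-graphs $G$ and $H$,

- (R1) $f\langle R,G,R,H\rangle=f\langle R,G\rangle\, f\langle R,H\rangle$,
- (R2) $f\langle R,R,H\rangle=f\langle R,H\rangle$.

For $s=0$ we take $R$ to be empty, and the definition says that $f$ is multiplicative.

**Definition 3.2.** The rows and columns of the *connection matrix* $M_k$ are indexed by $(s,s)$-graphs with $k$ further labeled vertices. The entry at $(G,H)$ is $f\langle R,G,R,H\rangle$, where the further labels of $G$ and $H$ are also identified. Let $r(k)$ be the rank of $M_k$. The *rank base* is $c=\max\{1,\sup_{k\ge1}r(k)^{1/k}\}$.

For $s=0$ this is the usual connection matrix. We always assume $c<\infty$. Since $r(0)=1$, we have $r(k)\le c^k$ for all $k$.

**Observation 3.3.** *We have $r(k+l)\ge r(k)r(l)$. Hence the supremum in Definition 3.2 is also the limit superior.*

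*Proof.* By (R1), the rows $[G_1,R,G_2]$ and the columns $[H_2,R,H_1]$ of $M_{k+l}$ form the Kronecker product of $M_k$ and $M_l$. ∎

**Definition 3.4.** Let $\Gamma$ be a finite set of labeled graphs, called *gadgets*. A *$\Gamma$-weighted graph* has a vertex set with $s$ inputs and $s$ outputs, all distinct, and a list of *slots*. A slot is a tuple of distinct vertices together with a linear combination of gadgets having that many labels.

Gluing these combinations onto their tuples and expanding gives a combination $G$ of $(s,s)$-graphs. The *value* of the weighted graph is $f\langle R,G\rangle$. Its *size* is the number of vertices plus the number of slots. In a path decomposition, the tuple of every slot must lie in some bag.

**Example 3.5.** Let $f$ count Hamiltonian cycles, and let $R$ be a path with two edges from the input to the output. Its middle vertex forces both edges. So $f\langle R,G\rangle$ counts the Hamiltonian paths between the input and the output of $G$, and $R$ is a root. The Hamiltonian cycles of any graph can be counted with one such evaluation per edge.

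Cut a Hamiltonian cycle of $\langle R,G,R,H\rangle$ at the $k$ further labels and the two middle vertices. If it changes sides at $j$ of the labels, then each side induces a perfect matching on $j+2$ points. Each remaining label is used by exactly one side. Hence $r(k)\le\sum_{j\text{ even}}\binom kj2^{k-j}m_{j+2}$, where $m_j$ is the rank of the matchings connectivity matrix [9] on $j$ points. This gives the last three rows of Table 1.

**Categories.** We use basic facts on $\mathbb F$-linear symmetric monoidal categories with duals [12]. Morphisms can be drawn as boxes joined by wires, which may cross and bend. Bending a wire identifies $\operatorname{Hom}(A\otimes Y,Z)$ with $\operatorname{Hom}(Y,A^*\otimes Z)$. Feeding an output $Z$ back into an input $Z$ gives the partial trace $\operatorname{tr}_Z$. We write $X^k$ for $X^{\otimes k}$, and $\mathbf 1=X^0$.

We always adjoin direct sums and images of idempotents. If the morphism spaces have finite dimension, then every object decomposes uniquely into indecomposables, by the Krull–Schmidt theorem. We write $[Z:Y]$ for the multiplicity of an indecomposable $Y$ in $Z$.

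The algebra $\operatorname{End}(Y)$ is local. Let $\lambda\colon\operatorname{End}(Y)\to\mathbb F$ be its residue map, which is nonzero exactly on the isomorphisms. Then $[Z:Y]$ is the rank of the pairing $(b,a)\mapsto\lambda(ba)$ on $\operatorname{Hom}(Z,Y)\times\operatorname{Hom}(Y,Z)$.

**Definition 3.6.** A *gluing category with base $c$* is such a category, generated under tensor products, sums, and summands by a self-dual object $X$. It comes with a summand $P$ of $X^s$ and satisfies the following.

- (C1) $\dim\operatorname{Hom}(X^a,X^b)\le c^{a+b}$ for all $a,b$.
- (C2) $\operatorname{End}(P)=\mathbb F\cdot\mathrm{id}_P\neq0$. For $\theta\in\operatorname{End}(P\otimes Z)$, define the scalar $t(\theta)$ by $\operatorname{tr}_Z(\theta)=t(\theta)\,\mathrm{id}_P$.
- (C3) For $\varphi\colon P\otimes X^a\to P\otimes X^b$ and $\psi$ in the opposite direction, $t(\psi\varphi)=t(\varphi\psi)$, and this pairing is nondegenerate.

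An object is *rooted* if it is isomorphic to a summand of some $P\otimes Z$. After fixing such embeddings, (C3) holds between any two rooted objects. In particular, $\dim\operatorname{Hom}(Y,Y')=\dim\operatorname{Hom}(Y',Y)$ for rooted $Y$ and $Y'$.

## 4 Partial solutions as morphisms

We construct a gluing category from $f$. Series composition of graphs has no identity, because inputs and outputs are distinct vertices. So we first find a gadget that simulates the identification of two vertices.

Let $H$ be an $(s,s)$-graph with two further labels $u$ and $v$. We write $H/uv$ for the result of identifying $u$ with $v$ and removing these two labels.

**Lemma 4.1.** *There is a linear combination $z$ of rows of $M_2$ such that*
$$f\langle R,z,R,H\rangle=f\langle R,H/uv\rangle$$
*whenever $u$ and $v$ are nonadjacent in $H$.*

*Proof.* Put $f'(H)=f\langle R,H/uv\rangle$. Let $x=\sum_{j\in J}\alpha_jH_j$ be a combination of graphs with $u,v$ nonadjacent, such that the corresponding combination of columns of $M_2$ is zero. Since $M_2$ has finite rank, it suffices to show that $f'(x)=0$. Suppose instead that $f'(x)=1$.

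Let $m\ge2$, and let $\sigma,\tau$ be permutations of $\{1,\dots,m\}$. Form $\langle R,x,\dots,R,x\rangle$ with $m$ copies of $x$, and add vertices $w_1,\dots,w_m$. In the $i$-th copy, identify $u$ with $w_{\sigma(i)}$ and $v$ with $w_{\tau(i)}$. Let $N[\sigma,\tau]$ be the value of $f$ on the result.

If $\sigma=\tau$, then $N[\sigma,\tau]=f'(x)^m=1$ by (R1). If $\sigma(i)\ne\tau(i)$, then the $i$-th copy is paired with the rest of the graph as in $M_2$, so $N[\sigma,\tau]=0$. Thus $N$ has rank $m!$.

Now expand all copies of $x$ and fix one term $(j_1,\dots,j_m)\in J^m$. Split the graph into two parts. The first is $[R,H_{j_1},R,\dots,H_{j_m},R]$ without the edges at the copies of $v$. The second consists of these edges and a separate copy of $R$. Their further labels are the $w_i$ and the neighbors of the copies of $v$. There are at most $Dm$ of these, where $D$ depends only on $x$.

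Since $u$ and $v$ are nonadjacent, the first part does not depend on $\tau$, and the second does not depend on $\sigma$. By (R2), the value of the term is the entry of a connection matrix at these two parts. Hence $m!\le|J|^mc^{Dm}$, which is false for large $m$. ∎

**Definition 4.2.** A *network* is a graph with additional undirected edges called *wires*, which may be loops, and with *cells*. A cell is a tuple of $2s$ distinct vertices, regarded as $s$ inputs and $s$ outputs. For $s=0$ a cell is merely a marker.

A network with at least one cell is evaluated as follows.

1. Subdivide every wire into three *links*, using two new vertices.
2. Assign each link to a cell, and order the links of each cell.
3. Replace a cell that has $m$ links by the chain $[R,R,z,R,\dots,z,R,R]$ with $m$ copies of $z$. For $m=0$ this is $[R,R,R]$.
4. Identify the further labels of each copy of $z$ with the ends of its link, and delete the link.

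Applying $f$ to the result gives a scalar, denoted by $\operatorname{val}$.

**Lemma 4.3.** *The scalar $\operatorname{val}$ does not depend on the choices made. It is unchanged by contracting a wire whose ends are distinct, nonadjacent, and not in a common cell.*

*Proof.* Consider a link whose ends are distinct and have no edge between them outside its own copy of $z$. By Lemma 4.1, we may replace the corresponding segment $[R,z,R]$ by $R$ and identify the two ends. The resulting graph does not depend on where the link was assigned or how it was oriented.

Every link meets this condition, because one of its ends is a subdivision vertex whose only other link leads to a third vertex. So links can be moved one at a time, which proves the first claim.

For the second claim, contract the three links of the wire in turn. The assumption on the ends of the wire ensures the condition for the last link. ∎

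Call a combination $x$ of $k$-labeled networks *negligible* if $\operatorname{val}(x\cdot K)=0$ for every $k$-labeled network $K$ that has a cell. Let $\operatorname{Hom}(X^a,X^b)$ be the space of combinations of $(a,b)$-networks modulo negligible ones. Composition is series composition, and the tensor product is disjoint union. Both preserve negligibility.

Identities, crossings, and bends are networks that consist only of wires. By Lemma 4.3, a morphism is unchanged if we attach a pendant wire to a labeled vertex and move the label to its other end. This gives the identity, symmetry, and duality axioms. We thus obtain a symmetric monoidal category in which $X$ is self-dual. Let $\rho\in\operatorname{End}(X^s)$ be the network consisting of one cell.

**Lemma 4.4.** *The morphism $\rho$ is idempotent. With its image as $P$, we obtain a gluing category with base $c$. Moreover:*

*(i) Every labeled network with a cell equals a combination of labeled graphs.*

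*(ii) We have $\rho=R$, and $\rho G\rho=f\langle R,G\rangle\rho$ for every $(s,s)$-graph $G$.*

*(iii) We have $[P\otimes X^k:P]\ge r(k)$.*

*Proof.* For (i), assign the links of the network to one of its own cells. The same argument turns each test network $K$ into a combination of graphs. So two combinations of graphs are equal as morphisms if $f$ agrees on their gluings with every graph.

A cell without links expands to $[R,R,R]$. Now (R2) gives $\rho=R$ and $\rho\rho=\rho$, and (R1) gives the rest of (ii). For any $(s,s)$-network $N$, statement (i) applies to $\rho N$. Hence $\rho N\rho=\rho(\rho N)\rho$ is a multiple of $\rho$. Also $\rho\ne0$, because $f\langle R,R\rangle=1$. This proves (C2).

For (C1), let $x$ be a $k$-labeled network and let $K$ be a test network. Assign all links to one cell of $K$, with those of $x$ first. By (R2) we may insert further copies of $R$, so that the chain of this cell reads
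$$[R,\ R,\ [R,z,R,\dots,z,R],\ R,\ [R,z,R,\dots,z,R],\ R].$$
The first inner bracket holds the links of $x$, and the second holds those of $K$. The first inner bracket and the expansion of $x$ form a combination $G_x$ of rows of $M_k$. Everything outside $G_x$ and its two neighboring copies of $R$ forms a combination $H_K$ of columns. Thus $\operatorname{val}(x\cdot K)=M_k[G_x,H_K]$, and the morphism space has dimension at most $r(k)$.

For (C3), choose representatives of $\varphi$ and $\psi$ that have cells. The scalar $t(\psi\varphi)$ is the value of the cyclic composition of $\varphi$, $\psi$, and $\mathrm{id}_{P\otimes X^a}$. Absorbing the identity leaves the cyclic composition of $\varphi$ and $\psi$, which is symmetric in the two.

If $\varphi\ne0$, then $\operatorname{val}(\varphi\cdot K)\ne0$ for some $K$. Since $\varphi$ absorbs the identities of $P\otimes X^a$ and $P\otimes X^b$, we may compose $K$ with these identities. This gives a morphism $\psi$ with $t(\psi\varphi)\ne0$.

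For (iii), attach $\rho$ at both ends of a row $G$ and of a column $H$ of $M_k$. This gives morphisms $a_G\colon P\to P\otimes X^k$ and $b_H\colon P\otimes X^k\to P$. By (ii), $b_Ha_G=M_k[G,H]\,\mathrm{id}_P$. So the pairing that defines $[P\otimes X^k:P]$ has rank at least $r(k)$. ∎

## 5 Bounded branching

In this section we work in any gluing category with base $c$. Let $\mathcal Y$ contain one representative of each indecomposable summand of the objects $P\otimes X^j$, $j\ge0$. Note that $P\in\mathcal Y$.

Fix $Y\in\mathcal Y$, a summand of $P\otimes X^j$. By (C3), there is an element $\omega\in\operatorname{End}(Y)$ with
$$t(\theta\omega)=\lambda(\theta)\qquad\text{for all }\theta\in\operatorname{End}(Y).$$
In particular, $t(\omega)=1$. The element $\omega$ detects copies of $Y$.

**Lemma 5.1.** *Let $Z$ be rooted. Then $[Z:Y]=\dim\{a\omega: a\in\operatorname{Hom}(Y,Z)\}$. Moreover, if $a\colon Y\to Z$ satisfies $a\omega\ne0$, then $a$ has a left inverse.*

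*Proof.* We have $\lambda(ba)=t(ba\omega)$. By (C3), this vanishes for all $b$ exactly when $a\omega=0$. This determines the rank of the pairing. If $\lambda(ba)\neq0$, then $ba$ is invertible, so $a$ has a left inverse. ∎

The element $\omega$ may well satisfy $\omega^2=0$. The next lemma says that this vanishing does not survive interaction with a root.

**Lemma 5.2.** *There is $\beta\in\operatorname{End}(P\otimes Y)$ with $(1\otimes\omega)\,\beta\,(1\otimes\omega)\ne0$.*

*Proof.* Let $\beta$ include $Y$ into $P\otimes X^j$, exchange the two factors $P$, and project back onto $Y$. Put $\psi=\beta(1\otimes\omega)$. Straightening the $P$-wire shows that
$$\operatorname{tr}_Y(\psi)=t(\omega)\,\mathrm{id}_P=\mathrm{id}_P.$$

Suppose that $(1\otimes\omega)\beta(1\otimes\omega)=0$. Take $m$ copies of $\psi$. For $g\in\operatorname{End}(Y^{\otimes m})$, feed their $Y$-outputs through $g$ back into their $Y$-inputs. This defines a linear map
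$$\Lambda\colon\operatorname{End}(Y^{\otimes m})\to\operatorname{End}(P^{\otimes m}).$$

We have $\Lambda(\mathrm{id})=\mathrm{id}_{P^{\otimes m}}$. This is nonzero, since a partial trace of the cyclic shift of $P^{\otimes m}$ equals $\mathrm{id}_P$.

Now let $g$ be a nontrivial permutation of the $m$ factors. Then the $Y$-output of some copy of $\psi$ enters a different copy, which begins with $\omega$. The diagram therefore contains $(1\otimes\omega)\beta(1\otimes\omega)$, so $\Lambda(g)=0$.

It follows that the $m!$ permutations are linearly independent in $\operatorname{End}(Y^{\otimes m})$. Indeed, multiplying a linear relation by $\sigma^{-1}$ and applying $\Lambda$ isolates the coefficient of $\sigma$. By (C1), we get $m!\le c^{2m(s+j)}$ for all $m$, a contradiction. ∎

**Lemma 5.3.** *For every object $Z$, we have $\dim\operatorname{Hom}(Y,Z)\le[Z\otimes X^{2s}:Y]$.*

*Proof.* Let $Q=P^*\otimes P$. This is a self-dual summand of $X^{2s}$. Bending the input $P$ of $\beta$ gives a morphism $\tilde\beta\colon Y\to Q\otimes Y$.

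Put $a=(1_Q\otimes\omega)\tilde\beta$. Lemma 5.2 says that $a\omega\ne0$. By Lemma 5.1, there is $b\colon Q\otimes Y\to Y$ with $ba=\mathrm{id}_Y$.

For $\alpha\colon Y\to Z$, let $\hat\alpha\colon Y\to Q^*\otimes Z$ arise from $\alpha b$ by bending $Q$. If $\hat\alpha\omega=0$, then bending back gives $\alpha b(1_Q\otimes\omega)=0$, and hence
$$\alpha=\alpha ba=\alpha b(1_Q\otimes\omega)\tilde\beta=0.$$
So the linear map $\alpha\mapsto\hat\alpha\omega$ is injective. The object $Q^*\otimes Z$ is rooted, so Lemma 5.1 gives
$$\dim\operatorname{Hom}(Y,Z)\le[Q^*\otimes Z:Y]\le[Z\otimes X^{2s}:Y].\qquad∎$$

For $Y\in\mathcal Y$, define
$$N(Y)=\bigoplus_{Y'\in\mathcal Y}Y'^{\,\oplus\dim\operatorname{Hom}(Y,Y')}.$$
This object has one summand for each independent map from $Y$ to a member of $\mathcal Y$.

**Lemma 5.4.** *The following hold for every $Y\in\mathcal Y$.*

*(i) The object $Y\otimes X^m$ has at most $c^{2m+2s}$ indecomposable summands.*

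*(ii) The object $N(Y)$ is a summand of $Y\otimes X^{2s}$.*

*(iii) If $Y\ne P$, then $\operatorname{Hom}(P,Y)=0$.*

*Proof.* Let $\mu=[Y\otimes X^m:Y]$. For every $\ell$,
$$\mu^\ell\le[Y\otimes X^{m\ell}:Y]\le\dim\operatorname{Hom}(Y,Y\otimes X^{m\ell})\le c^{2(s+j)+m\ell}.$$
Letting $\ell$ grow gives $\mu\le c^m$, a bound that no longer depends on $j$. By bending and Lemma 5.3,
$$\dim\operatorname{End}(Y\otimes X^m)=\dim\operatorname{Hom}(Y,Y\otimes X^{2m})\le[Y\otimes X^{2m+2s}:Y]\le c^{2m+2s}.$$
This proves (i).

For (ii), apply Lemma 5.3 to $Y'$. It gives
$$\dim\operatorname{Hom}(Y,Y')=\dim\operatorname{Hom}(Y',Y)\le[Y\otimes X^{2s}:Y'].$$

For (iii), the element $\omega$ belonging to $P$ is $\mathrm{id}_P$. By Lemma 5.1, every nonzero map $P\to Y$ has a left inverse. As $Y$ is indecomposable, such a map forces $Y=P$. ∎

## 6 Algorithm

### 6.1 Fast transitions

For an object $Z$, let
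$$W(Z,\ell)=\operatorname{Hom}(P,Z\otimes X^\ell),\qquad h(Z,\ell)=\dim W(Z,\ell).$$
The table for a bag of size $k$ is a vector in $W(P,k)$. By (C1), $h(P,k)\le c^{k+2s}$.

For each $Y\in\mathcal Y$, fix a decomposition $Y\otimes X\cong\bigoplus_iY_i$ with $Y_i\in\mathcal Y$. It induces
$$W(Y,\ell)=\bigoplus_iW(Y_i,\ell-1).$$
By Lemma 5.4(iii), $W(Y,0)$ is $\mathbb F$ if $Y=P$ and is zero otherwise. So this recursion gives coordinates on $W(Y,\ell)$. They are indexed by the walks of length $\ell$ from $Y$ to $P$ in the branching graph, which has one arc from $Y$ to each summand $Y_i$.

Also fix a set $\Theta(Y)$ consisting of a basis of $\operatorname{Hom}(Y,Y')$ for every $Y'\in\mathcal Y$, with $\Theta(P)=\{\mathrm{id}_P\}$. By Lemma 5.4, the constant $B=c^{6s+2}$ bounds both $|\Theta(Y)|$ and the number of summands $Y_i$.

**Lemma 6.1.** *There is a linear circuit of size at most $2B^2\ell\cdot h(Y,\ell+2s)$ that, given $v\in W(Y,\ell)$, computes the vectors $(\theta\otimes1_{X^\ell})v$ for all $\theta\in\Theta(Y)$.*

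*Proof.* For $\ell=0$ there is nothing to compute. Let $\ell\ge1$, and write $v=(v_i)_i$ with $v_i\in W(Y_i,\ell-1)$. Recursively compute $(\theta'\otimes1)v_i$ for all $i$ and all $\theta'\in\Theta(Y_i)$. Since $\sum_ih(Y_i,\ell-1+2s)=h(Y,\ell+2s)$, this costs at most $2B^2(\ell-1)\,h(Y,\ell+2s)$.

Let $\theta\colon Y\to Y'$ belong to $\Theta(Y)$. In the fixed decompositions, $\theta\otimes1_X$ is a matrix of morphisms $\theta_{li}\colon Y_i\to Y'_l$. Each $\theta_{li}$ is a linear combination of elements of $\Theta(Y_i)$.

The $l$-th block of $(\theta\otimes1)v$ is $\sum_i(\theta_{li}\otimes1)v_i$. Hence every output coordinate is a combination of at most $B^2$ values that are already computed.

The total number of output coordinates is $h(N(Y),\ell)$. By Lemma 5.4(ii), this is at most $h(Y,\ell+2s)$. So the last step costs at most $2B^2h(Y,\ell+2s)$. ∎

**Lemma 6.2.** *Fix a morphism $g\colon X^a\to X^b$. The linear map*
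$$W(P,j+a+\ell)\to W(P,j+b+\ell),\qquad v\mapsto(1_{P\otimes X^j}\otimes g\otimes1_{X^\ell})v,$$
*has a linear circuit of size $O((\ell+1)c^{j+\ell})$.*

*Proof.* Iterating the fixed decompositions writes $P\otimes X^j$ as a direct sum of members of $\mathcal Y$. The map acts separately on the block $W(Y,a+\ell)$ of each summand $Y$.

Decompose $Y\otimes X^a$ and $Y\otimes X^b$ in the same way, each into $O(1)$ summands. Then $1_Y\otimes g$ is a matrix of morphisms between these summands. Apply Lemma 6.1 to the component of $v$ at each summand of $Y\otimes X^a$. This costs $O(\ell\cdot h(Y,a+\ell+2s))$ in total. Each of the $h(Y,b+\ell)$ output coordinates is then a combination of $O(1)$ computed values.

Summing over the summands $Y$ gives
$$O\big(\ell\cdot h(P,j+a+\ell+2s)+h(P,j+b+\ell)\big)=O\big((\ell+1)c^{j+\ell}\big).\qquad∎$$

Fix finitely many morphisms between powers of $X$, called *generators*. A *program* is a composable sequence of steps $1_{X^j}\otimes g\otimes1_{X^\ell}$ starting at $\mathbf 1$, where each $g$ is a linear combination of generators. Its *width* is the largest power of $X$ that occurs.

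**Corollary 6.3.** *Suppose that a program of width $k$ and length $n$ composes to the morphism $\pi$. Then the coordinates of $1_P\otimes\pi$ are computed from the coefficients of the program by a circuit of size $O(kc^kn)$.*

*Proof.* Start with $\mathrm{id}_P\in W(P,0)$. In each step, apply Lemma 6.2 to every generator that occurs, and form the required linear combination. ∎

### 6.2 A uniform algorithm for multiplicative parameters

The circuits above depend on constantly many field elements for each $Y\in\mathcal Y$, but $\mathcal Y$ may be infinite. For $s=0$ we can replace $\mathcal Y$ by a finite set.

**Theorem 6.4** (Deligne [11]; Coulembier, Etingof, and Ostrik [6, Theorem 1.1]). *Let $\mathcal C$ be a semisimple abelian $\mathbb F$-linear symmetric monoidal category with duals, with $\operatorname{End}(\mathbf 1)=\mathbb F$ and all objects of finite length. Suppose that, for every object $V$, the length of $V^{\otimes m}$ grows at most exponentially in $m$. Then there is a linear symmetric monoidal functor $\Phi\colon\mathcal C\to\mathcal F$. Here $\mathcal F$ is the category of finite-dimensional super vector spaces in characteristic $0$, and the Verlinde category $\mathrm{Ver}_p$ in characteristic $p$.*

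We only need that $\mathcal F$ is semisimple, has finitely many simple objects, and has $\operatorname{End}(\mathbf 1)=\mathbb F$.

Consider a gluing category with $s=0$. Lemma 5.3 says that $\dim\operatorname{Hom}(Y,Y')\le[Y':Y]$ for all indecomposables $Y$ and $Y'$. So the category is semisimple. The growth condition follows from (C1), because the length of an object is at most the dimension of its endomorphism algebra. Thus $\Phi$ exists. It remains to check that applying $\Phi$ does not enlarge the tables.

**Lemma 6.5.** *For all $m$, we have $\dim\operatorname{Hom}(\mathbf 1,\Phi(X)^m)\le c^m$.*

*Proof.* Let $\mu$ be this dimension, so that $\mathbf 1^{\oplus\mu}$ is a summand of $\Phi(X)^m$. The permutations of $\ell$ blocks $\Phi(X)^m$ act on the summand $(\mathbf 1^{\oplus\mu})^{\otimes\ell}$ as they do on $(\mathbb F^\mu)^{\otimes\ell}$. They are images of elements of $\operatorname{End}(X^{m\ell})$. So their span has dimension at most $c^{2m\ell}$.

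We bound this span from below by a standard argument. Let $\sigma$ be a permutation without a decreasing subsequence of length $\mu+1$. Color its positions with $\mu$ colors so that $\sigma$ increases on each color class. This coloring is a word $x$, and $\sigma$ moves it to a word $y$.

Every other permutation that moves $x$ to $y$ has more inversions than $\sigma$. Indeed, repeatedly uncrossing pairs within a color class lowers the number of inversions and ends at $\sigma$. The matrix entries at the pairs $(x,y)$ thus form a triangular system, so these permutations act linearly independently.

By the Robinson–Schensted correspondence, their number is $\sum_\nu d_\nu^2$. Here $\nu$ ranges over the shapes of size $\ell$ with at most $\mu$ rows, and $d_\nu$ counts standard tableaux of shape $\nu$. The same correspondence for words gives $\mu^\ell=\sum_\nu d_\nu e_\nu$, where $e_\nu$ counts semistandard tableaux with entries at most $\mu$.

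For fixed $\mu$, both $e_\nu$ and the number of shapes are polynomial in $\ell$. Hence $\mu^{2\ell}\le\ell^{O(1)}c^{2m\ell}$. Letting $\ell$ grow gives $\mu\le c^m$. ∎

**Corollary 6.6.** *Let $s=0$. A deterministic algorithm evaluates any program from $\mathbf 1$ to $\mathbf 1$ of width $k$ and length $n$ with $c^kk^{O(1)}n$ operations, using finitely many constants.*

*Proof.* Applying $\Phi$ does not change the resulting scalar. In $\mathcal F$, use the proofs of Lemmas 6.1 and 6.2 with $\Phi(X)$ in place of $X$, with $P=\mathbf 1$, and with the simple objects as $\mathcal Y$. Here $\Theta(Y)=\{\mathrm{id}_Y\}$ and $N(Y)=Y$, and Lemma 6.5 bounds the table sizes.

The branching graph is now finite. A generator changes only the corresponding steps of a walk, according to a fixed finite table. The walks can be listed and indexed with overhead polynomial in $k$. ∎

### 6.3 Proof of the main theorem

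*Proof of Theorem 1.1.* We use the category of Lemma 4.4, with the following generators:

- the one-vertex graphs $\mathbf 1\to X$ and $X\to\mathbf 1$, which introduce and forget a vertex;
- the crossing of two wires;
- for each gadget with $d$ labels, the morphism $X^d\to X^d$ made of $d$ wires with the gadget glued onto their outputs.

Add the $2s$ inputs and outputs to every bag. Traverse the decomposition, keeping one wire for each vertex of the current bag. Process each slot in one bag that contains its tuple, using $O(k)$ crossings to make its wires consecutive.

This gives a program of width $k+O(1)$ and length $O(kn)$. It composes to the input graph $G$, with every vertex stretched into a path of wires. By Lemma 4.3 these wires can be contracted. So the program computes $G$ as a morphism $\pi\colon\mathbf 1\to X^{2s}$.

Let $\kappa\colon P\otimes X^{2s}\to P$ connect the incoming $P$-wire to the first $s$ wires, and connect the last $s$ wires to the outgoing $P$-wire. By Lemma 4.4(ii),
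$$\kappa(1_P\otimes\pi)=\rho G\rho=f\langle R,G\rangle\,\mathrm{id}_P.$$
Composition with $\kappa$ is a fixed linear functional on $W(P,2s)$. Part (a) now follows from Corollary 6.3, and part (b) from Corollary 6.6. ∎

The following consequence is in the spirit of the random action weights in [3]. Only the support of $f$ matters in it, so we may choose the nonzero values to make the rank small.

**Corollary 6.7.** *Let $f$ be multiplicative with rank base $c$, over the algebraic closure of $\mathbb F_p$ or $\mathbb Q$. Suppose that each slot has a list of gadgets from $\Gamma$ with costs in $\{0,\dots,n\}$. There is a Monte Carlo algorithm without false positives that decides, in time $c^kn^{O(1)}$, whether some choice of gadgets of total cost $b$ yields a graph $G$ with $f(G)\ne0$.*

*Proof.* Give gadget $\gamma$ in slot $e$ the coefficient $x_{e,\gamma}\,y^{\operatorname{cost}(e,\gamma)}$. Different choices give different monomials in the variables $x_{e,\gamma}$. So the coefficient of $y^b$ is a nonzero polynomial exactly on yes-instances. Substitute random values for these variables from a set of size $2n$, and interpolate in $y$ using Theorem 1.1(b). The Schwartz–Zippel lemma bounds the error by $1/2$. ∎

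## 7 Linear clique-width

In this section graphs are simple, undirected, and vertex-colored from a finite set, and $f$ is multiplicative. A *linear $k$-expression* builds a graph with labels $1,\dots,k$ from the empty graph. Its operations are adding a labeled vertex, relabeling $i$ to $j$, and adding all edges between two different labels.

A *$k$-legged graph* is a graph with vertex sets $A_1,\dots,A_k$, called *legs*, which may overlap. If $H$ has legs $B_1,\dots,B_k$, then $G*H$ is the disjoint union together with all edges between $A_i$ and $B_i$, for every $i$. The *join connection matrix* $J_k$ has the entries $f(G*H)$. Overlapping legs correspond to multi-clique-width [15], and allowing them may increase the rank.

**Lemma 7.1.** *Suppose that $J_k$ has rank at most $c^k$ for all $k$. Then there is a combination $z$ of $2$-legged graphs with the following property. If $H$ has two disjoint legs $A$ and $B$, and $H^+$ is $H$ with all edges between $A$ and $B$ added, then $f(z*H)=f(H^+)$.*

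*Proof.* We argue as in Lemma 4.1. If $z$ does not exist, then some combination $x$ of graphs with disjoint legs gives the zero column of $J_2$ and satisfies $f(x^+)=1$.

Take $m$ copies of $x$ and permutations $\sigma,\tau$. Join the leg $A$ of copy $i$ to the leg $B$ of copy $i'$ whenever $\sigma(i)=\tau(i')$. If $\sigma=\tau$, then the value of $f$ is $1$. If $\sigma(i)\ne\tau(i)$, then both legs of copy $i$ are joined only to other copies, so the value is $0$. These values form a matrix of rank $m!$.

Now fix one term in each copy. Put the vertices of all legs $A$ on the left and all other vertices on the right. One leg per left vertex produces the edges between the two sides within each copy. Further, $m$ legs produce the joins: the leg $A$ of copy $i$ has number $\sigma(i)$, and the leg $B$ of copy $i'$ has number $\tau(i')$.

The left graph does not depend on $\tau$, the right graph does not depend on $\sigma$, and there are $O(m)$ legs. Summing over the $2^{O(m)}$ choices of terms gives $m!\le2^{O(m)}$, a contradiction. ∎

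*Proof of Theorem 1.3.* Let $\operatorname{Hom}(X^a,X^b)$ consist of the combinations of $(a+b)$-legged graphs, modulo the kernel of $J_{a+b}$. Composition joins the middle legs, and the tensor product is disjoint union.

Attaching $z$ to a leg does not change a morphism. This follows from Lemma 7.1, because a leg of a graph and a leg of its context are disjoint. Hence copies of $z$ provide identities, crossings, and bends.

Condition (C1) is the rank bound. Condition (C2), with $P=\mathbf 1$, is multiplicativity. Condition (C3) holds because $t(\psi\varphi)=f(\varphi*\psi)$. So this is a gluing category with $s=0$.

We represent a labeled graph by taking its label classes as legs. The following fixed morphisms suffice:

- A one-vertex graph introduces a vertex of a given color.
- The empty graph with one leg creates an empty leg or deletes a leg.
- The combination $z$ with its output leg duplicated copies a leg.
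- The combination $z$ with its input leg duplicated merges two legs.

To add a vertex, introduce it and merge its leg into the required label. To relabel $i$ to $j$, merge the two legs and create an empty leg for $i$. To join two labels, copy both legs and apply $z$ to one copy of each. This last step is valid because label classes are disjoint.

Start with $k$ empty legs and delete all legs at the end. The expression becomes a program of width $k+O(1)$ and length $O(kn)$, whose value is $f(G)$. Corollary 6.6 completes the proof. ∎

## 8 Lower bound

We return to the category of Section 4. It contains arbitrary linear gates on $r(m)$ states, and these can simulate the dynamic program for 3-SAT.

**Lemma 8.1.** *Let $0<\varepsilon<c-1$. There are a finite set $\Gamma$, a number $\delta>0$, and a polynomial-time reduction with the following properties. Its input is a 3-CNF formula $\phi$ with a primal path decomposition of width $w$. Its output is a $\Gamma$-weighted graph with a path decomposition of width $k$, where $(c-\varepsilon)^k=O((2-\delta)^w)$. The coefficients are affine in indeterminates $x_v$, one for each variable $v$, and the value is*
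$$F_\phi=\sum_{\alpha\models\phi}\ \prod_{v:\,\alpha(v)=1}x_v.$$

*Proof.* By Observation 3.3, we can choose $m$ such that $b=\lfloor\log_2r(m)\rfloor$ satisfies
$$(m+2s)\log_2(c-\varepsilon)<b.$$
By Lemma 4.4(iii), there are morphisms $a_y\colon P\to P\otimes X^m$ and $a'_y\colon P\otimes X^m\to P$, for $y\in\{0,1\}^b$, such that $a'_ya_{y'}$ is $\mathrm{id}_P$ for $y=y'$ and is zero otherwise.

Thus a *block* $P\otimes X^m$ stores $b$ bits. Every linear map on the bit strings of at most three blocks is realized by a combination of tensor products of the morphisms $a_ya'_{y'}$. By Lemma 4.4(i), these products, as well as $a_0$ and $a'_0$, are combinations of graphs. Let $\Gamma$ consist of $R$ and the finitely many graphs that occur.

Use $q=\lceil(w+1)/b\rceil$ blocks, each with its own $P$-wire, and initialize each with $a_0$. Traverse the decomposition of $\phi$, storing each variable of the current bag in one bit. Write $e_0,e_1$ for the two states of a bit, and apply the following maps.

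- To introduce $v$ in an unused bit, map $e_0$ to $e_0+x_ve_1$ and $e_1$ to $0$.
- To check a clause, keep the bit strings that satisfy it and map the others to $0$.
- To forget a variable, map both $e_0$ and $e_1$ to $e_0$.

After all variables are forgotten, apply $a'_0$ to each block. The resulting morphism is $F_\phi\cdot\mathrm{id}_{P^{\otimes q}}$.

Each operation becomes one slot. Its inputs are the current vertices of its blocks, and its outputs are new vertices that become current. By Lemma 4.3, omitting the identity wires on the other blocks does not change the morphism.

Finally, connect the output of the $i$-th $P$-wire to the input of the next by a copy of $R$, for $i<q$. This gives a combination $G$ of $(s,s)$-graphs with $\rho G\rho=F_\phi\,\rho$. By Lemma 4.4(ii), its value is $F_\phi$.

The bags need to hold the $qs$ initial vertices, the $q(m+s)$ current vertices, and the outputs of one slot. Hence $k\le(m+2s)w/b+O(1)$. The choice of $m$ gives the required $\delta$. ∎

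*Proof of Theorem 1.2.* The polynomial $F_\phi$ is nonzero exactly when $\phi$ is satisfiable. In characteristic $0$, set all $x_v$ to $1$. In characteristic $p$, choose them at random from an extension field whose size is at least twice the number of variables. By Lemma 8.1, an algorithm with base $c-\varepsilon$ would then decide 3-SAT in randomized time $(2-\delta)^wn^{O(1)}$. ∎

Lemma 8.1 also applies to the circuit model of Theorem 1.1(a). Circuits with base $c-\varepsilon$ would give circuits of size $(2-\delta)^wn^{O(1)}$ for the polynomials $F_\phi$.

## 9 Conclusion

For multiplicative graph parameters in any characteristic, the growth rate of the connection rank is attained by an algorithm on path decompositions. With weighted gadgets in the input, it is the optimal base under the randomized pw-SETH. The upper bound extends to linear clique-width and, non-uniformly, to parameters with a root. In each case the rank bound itself forces a basis with fast transitions.

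Three questions remain. The first is whether Theorem 1.1(a) can be made uniform, and whether the root can be dropped altogether. The second concerns tree-like decompositions, where two tables must be multiplied and our method gives no tight bound.

The third is the counterpart for decision and optimization raised in [3]: does the size of the largest triangular submatrix always determine the base? We do not settle this. Corollary 6.7 gives the upper bound on path decompositions whenever some multiplicative reweighting brings the rank down to that size.

## References

1. D. Benson, P. Etingof, V. Ostrik. New incompressible symmetric tensor categories in positive characteristic. *Duke Math. J.*, 2023.
2. H. L. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. *Inf. Comput.*, 2015.
3. N. Bojikian, S. Kratsch. A tight Monte-Carlo algorithm for Steiner Tree parameterized by clique-width. arXiv, 2023.
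4. M. Clausen. Fast generalized Fourier transforms. *Theor. Comput. Sci.*, 1989.
5. K. Coulembier. Monoidal abelian envelopes. *Compos. Math.*, 2021.
6. K. Coulembier, P. Etingof, V. Ostrik. On Frobenius exact symmetric tensor categories. *Ann. of Math.*, 2023.
7. K. Coulembier, J. Flake. The Benson–Etingof–Ostrik conjecture for finite tensor categories. arXiv:2610.04096.
8. R. Curticapean, N. Lindzey, J. Nederlof. A tight lower bound for counting Hamiltonian cycles via matrix rank. *SODA*, 2018.
9. M. Cygan, S. Kratsch, J. Nederlof. Fast Hamiltonicity checking via bases of perfect matchings. *J. ACM*, 2018.
10. M. Cygan, J. Nederlof, M. Pilipczuk, M. Pilipczuk, J. M. M. van Rooij, J. O. Wojtaszczyk. Solving connectivity problems parameterized by treewidth in single exponential time. *ACM Trans. Algorithms*, 2022.
11. P. Deligne. Catégories tensorielles. *Mosc. Math. J.*, 2002.
12. P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik. *Tensor Categories*. AMS, 2015.
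13. P. Etingof, D. Penneys. Rigidity of non-negligible objects of moderate growth in braided categories. arXiv:2412.17681.
14. M. Freedman, L. Lovász, A. Schrijver. Reflection positivity, rank connectivity, and homomorphism of graphs. *J. Amer. Math. Soc.*, 2007.
15. M. Fürer. Multi-clique-width. *ITCS*, 2017.
16. F. Hegerfeld, S. Kratsch. Tight algorithms for connectivity problems parameterized by clique-width. *ESA*, 2023.
17. M. Lampis. The primal pathwidth SETH. *SODA*, 2025.
18. M. Lampis, M. Vasilakis. The primal pathwidth ETH. arXiv:2612.30809.
19. D. Lokshtanov, D. Marx, S. Saurabh. Known algorithms on graphs of bounded treewidth are probably optimal. *ACM Trans. Algorithms*, 2018.
20. L. Lovász. *Large Networks and Graph Limits*. AMS, 2012.
21. L. Lovász, B. Szegedy. Contractors and connectors of graph algebras. *J. Graph Theory*, 2009.
22. J. Nederlof. Algorithms for NP-hard problems via rank-related parameters of matrices. In *Treewidth, Kernels, and Algorithms*, 2020.
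23. OpenAI. Fiber functors for finite symmetric tensor categories in positive characteristic. Preprint, 2026.
24. A. Schrijver. Characterizing partition functions of the edge-coloring model by rank growth. *J. Combin. Theory Ser. A*, 2015.
25. W. Whistler. Mixed partition functions are exactly the graph parameters of exponentially bounded edge-connection rank. arXiv:2607.27198.
26. T. Kotek, J. A. Makowsky. Connection matrices and the definability of graph parameters. *Log. Methods Comput. Sci.*, 2014.
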